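\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{fed}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exas}[teo]{Examples}

\def\N{\mathbb N}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cQ{\mathcal Q}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\fS{\mathfrak S}\def\sF{\mathsf F}\def\bu{\mathbf u}
\def\al{\alpha}\def\vp{\varphi}\def\noi{\noindent}

\begin{document}
\title{On the automorphisms of $\cB(\cH)$\\ modulo an operator ideal}
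\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a proper two-sided ideal $\cJ$ of the algebra $\cB(\cH)$ of bounded operators on a separable Hilbert space. We determine when the quotient $\cB(\cH)/\cJ$ provably has only inner $*$-automorphisms, a question which Brown, Douglas and Fillmore asked for the compact operators. Suppose that the singular value sequences of $\cJ$ are stable under the adjoint of the Ces\`aro operator. Then, in ZFC, every unital $*$-homomorphism $\cB(\cH)\to\cB(\cH)/\cJ$ is conjugate to an amplification, and every automorphism of the quotient is inner. For every other ideal, the Continuum Hypothesis gives $2^{\aleph_1}$ outer automorphisms. No norm or definability assumption is made on $\cJ$. The Macaev ideal is a second exact threshold: it decides whether such an automorphism can remain outer on the Calkin algebra. Finally, the Open Colouring Axiom makes all automorphisms inner for each symmetrically normed ideal $\fS_\Phi$. For these ideals, innerness is therefore a theorem of ZFC when the upper Boyd index is finite, and is independent of ZFC otherwise.
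\end{abstract}

\section{Introduction}

Throughout, $\cH$ is a complex Hilbert space of countably infinite dimension, and $\cJ$ is a \textit{proper operator ideal}, that is, a two-sided ideal of $\cB(\cH)$ different from $\{0\}$ and $\cB(\cH)$. We write $\cK$ for the compact operators. The restricted unitary group $\cU_\cJ(\cH)=\cU(\cH)\cap(I+\cJ)$ consists of the unitaries which become trivial in the $*$-algebra
$$
\cQ_\cJ:=\cB(\cH)/\cJ ,
$$
introduced by Calkin \cite{Ca}. All homomorphisms and automorphisms will preserve the involution unless the contrary is said.

Belti\c{t}\u{a}, Patnaik and Weiss \cite{BPW} began the study of orthonormal bases, Cartan subalgebras and diagonalization up to the action of $\cU_\cJ(\cH)$. Criteria for restricted equivalence were given by Kaftal and Loreaux \cite{KL} for projections and by Loreaux \cite{Lo} for normal operators with finite spectrum. Chiumiento and Massey \cite{CM} treated all diagonalizable operators, with a characterization when $\cJ$ is arithmetic mean closed. Each of these results recovers spatial information from congruences modulo $\cJ$. They lead to a more basic question: how much of the Hilbert space does $\cQ_\cJ$ remember? In particular, does every automorphism of $\cQ_\cJ$ come from a change of basis and a power of the shift?

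For $\cJ=\cK$ this is the problem of Brown, Douglas and Fillmore \cite{BDF} on outer automorphisms of the Calkin algebra. Phillips and Weaver \cite{PW} constructed outer automorphisms from the Continuum Hypothesis (CH), and Farah \cite{Fa} proved that there are none under Todor\v{c}evi\'c's Open Colouring Axiom (OCA). Vaccaro \cite{Va} described the endomorphisms under OCA, and the recent preprint \cite{Ind} shows that automorphisms preserve the Fredholm index. This line of work, surveyed in \cite{FGVV}, concerns quotients by closed ideals, and $\cK$ is the only proper operator ideal which is closed.

The purpose of this paper is to treat all proper operator ideals. The answer is governed by the Copson operator, which is the adjoint of the arithmetic mean. Call $\cJ$ \textit{Copson stable} if
\begin{equation}\label{copson}
X\in\cJ\quad\Longrightarrow\quad
\operatorname{diag}\Big(\sum_{j\geq n}\frac{s_j(X)}{j}\Big)_{n\geq1}\in\cJ ,
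\end{equation}
where $s_j(X)$ are the singular values. Let $\fS_\omega=\{X:\sum_j s_j(X)/j<\infty\}$ be the Macaev ideal. We show that the proper ideals fall into three classes.
\begin{enumerate}
\item If $\cJ$ is Copson stable, every automorphism of $\cQ_\cJ$ is inner. Indeed, every unital homomorphism $\cB(\cH)\to\cQ_\cJ$ is spatial. No additional axiom is needed.
\item If $\cJ\subseteq\fS_\omega$ is not Copson stable, CH gives outer automorphisms of $\cQ_\cJ$. Nevertheless, in ZFC, every automorphism of $\cQ_\cJ$ induces an inner automorphism of the Calkin algebra.
\item If $\cJ\not\subseteq\fS_\omega$, CH gives automorphisms of $\cQ_\cJ$ which induce outer automorphisms of the Calkin algebra.
\end{enumerate}
We also extend Farah's theorem to all the ideals $\fS_\Phi$ defined by a symmetric norming function. In that family, the independence phenomenon occurs exactly when \eqref{copson} fails.

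Several of our tools have predecessors. Voiculescu \cite{Vo} identified $\fS_\omega$ as the threshold for the existence of quasicentral approximate units relative to normed ideals. Our use of isometries with orthogonal ranges, and of slowly varying functions along a filtration of exponential growth, comes from his theory. Producing automorphisms along a binary tree of height $\omega_1$ is the scheme of \cite{PW}; we pass the limit stages by splicing infinite products in $\cU_\cJ(\cH)$. The argument under OCA adapts the strategy of Veli\v{c}kovi\'c \cite{Ve} and Farah \cite{Fa}, and uses Farah's theorem.

The paper is organized as follows. Section \ref{prelim} contains background and two estimates for isometries with orthogonal ranges. In Section \ref{rigidity} we state and prove the two characterizations (Theorems \ref{main} and \ref{macaev}), and then give examples and consequences. Section \ref{normed} deals with the ideals $\fS_\Phi$ (Theorem \ref{oca} and Corollary \ref{indep}).

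\section{Preliminaries}\label{prelim}

\noi\textbf{Operator ideals.} Our reference is \cite{GK}. The number $s_n(X)$ is the distance from $X$ to the operators of rank less than $n$. It is lower semicontinuous in the weak operator topology (WOT), and
$$
s_{m+n-1}(X+Y)\le s_m(X)+s_n(Y),\qquad s_{m+n-1}(XY)\le s_m(X)s_n(Y).
$$
Also, $s_{Nn}(I_N\otimes X)=s_n(X)$. Let $c_0^\downarrow$ be the cone of non-increasing null sequences. The characteristic set $\Sigma(\cJ)=\{s(X):X\in\cJ\}$ is a hereditary subcone of $c_0^\downarrow$. We have $X\in\cJ$ as soon as $s_{cn}(X)\le c\,\al_n$ for all $n$, for some $c\in\N$ and $\al\in\Sigma(\cJ)$. For an operator between different spaces, $X\in\cJ$ means $s(X)\in\Sigma(\cJ)$.

We use a dyadic form of the Copson operator,
$$
\tau(\al)_n=\sum_{k\ge0}\al_{2^kn},\qquad\text{for which}\qquad
\sum_{j\ge n}\frac{\al_j}{j}\le\tau(\al)_n\le\al_n+2\sum_{j\ge n}\frac{\al_j}{j}.
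$$
Thus $X\in\fS_\omega$ if and only if $\tau(s(X))_1<\infty$, and $\cJ$ is Copson stable if and only if $\tau(\Sigma(\cJ))\subseteq\Sigma(\cJ)$.

\begin{rem}\label{largest}
Since $\tau^r(\al)_1=\sum_k\binom{k+r-1}{r-1}\al_{2^k}$, there is a largest Copson stable ideal,
$$
\cL=\{X:\ s_n(X)=O((\log n)^{-r})\text{ for every }r\}\subseteq\fS_\omega .
$$
Clearly $X^*X\in\cL$ implies $X\in\cL$. The arithmetic means $\bar\al_n=(\al_1+\dots+\al_n)/n$ satisfy $\bar\al_n\le\al_1n^{-1/2}+\al_{\lceil\sqrt n\rceil}$, so $\Sigma(\cL)$ is also invariant under $\al\mapsto\bar\al$.
\end{rem}

\noi\textbf{The quotient algebras.} We write $[X]$ for the class of $X$ in $\cQ_\cJ$, and call $X$ a \textit{lift} of $[X]$. An automorphism is \textit{inner} if it is conjugation by a unitary of $\cQ_\cJ$. As $\cK/\cJ$ is the unique maximal ideal of $\cQ_\cJ$, every automorphism of $\cQ_\cJ$ induces one of $\cQ_\cK$.

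\begin{lem}\label{lifts}
The following hold, with congruences taken modulo $\cJ$.
\begin{itemize}
\item[i)] Every projection of $\cQ_\cJ$ lifts to a projection.
\item[ii)] If $X^*X\equiv I$, the partial isometry $V$ in the polar decomposition of $X$ has finite-dimensional kernel and $V\equiv X$. If also $XX^*\equiv I$, then $V$ is Fredholm. If instead $I-XX^*$ is not compact, then $X$ is congruent to an isometry.
\item[iii)] {\rm(Calkin \cite{Ca})} The centre of $\cQ_\cJ$ consists of the scalars.
\end{itemize}
\end{lem}
\begin{proof}
For i), take a self-adjoint lift $X$. The operator $X-\chi_{(1/2,\infty)}(X)$ is $X^2-X$ times a bounded function of $X$. For ii), note that $|X|-I=(X^*X-I)(|X|+I)^{-1}\in\cJ$. In the last case the range of $V$ has infinite codimension, so $V$ extends to an isometry.

For iii), the Calkin algebra has trivial centre, so it suffices to consider a compact self-adjoint $X$ with central class. Write $Xe_n=\lambda_ne_n$. Choose an injection $\sigma:\{n:\lambda_n\ne0\}\to\N$ with $|\lambda_{\sigma(n)}|\le|\lambda_n|/2$, and let $V$ be the partial isometry $e_n\mapsto e_{\sigma(n)}$. Then $|XV-VX|\ge|X|/2$, so $X\in\cJ$.
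\end{proof}

We also need the following case of the Johnson--Parrott theorem \cite{JP}: an operator on $\cH\otimes\cM$ which commutes with $\cB(\cH)\otimes I$ modulo compact operators is a compact perturbation of an operator $I\otimes Q$.

\begin{fed}
Let $\cI\supseteq\cJ$ be a proper ideal. A unital homomorphism $\vp:\cB(\cH)\to\cQ_\cJ$ is \textit{spatial modulo $\cI$} if there are a separable Hilbert space $\cM$ and a Fredholm partial isometry $V:\cH\otimes\cM\to\cH$ such that, for every $x$, the lifts of $\vp(x)$ are congruent to $V(x\otimes I)V^*$ modulo $\cI$. When $\cI=\cJ$ we say that $\vp$ is \textit{spatial}.
\end{fed}

\noi\textbf{Row isometries.} By a \textit{row isometry} we mean a pair $S=(S_1,S_2)$ of isometries with orthogonal ranges, viewed also as an isometry $\cH\oplus\cH\to\cH$.

\begin{lem}\label{poincare}
Let $S,S'$ be row isometries and put $\partial X=XS-S'(X\oplus X)$. If $X$ is compact, then
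$$
s_{2n}(X)\le2\,\tau(s(\partial X))_n,\qquad n\ge1 .
$$
In particular, if $\cJ$ is Copson stable, a compact operator which commutes with $S_1$ and $S_2$ modulo $\cJ$ belongs to $\cJ$.
\end{lem}
\begin{proof}
For $m\ge n$ we have $s_m(X)=s_{2m}(S'(X\oplus X))\le s_{2m-n}(X)+s_n(\partial X)$. Taking $m=2n$ and then $m=3n$ gives $s_{2n}(X)\le s_{4n}(X)+2s_n(\partial X)$. Now iterate, and use that $s_m(X)\to0$.
\end{proof}

\begin{lem}\label{harmonic}
Let $S$ be a row isometry and $\Psi_S(X)=\frac12(S_1^*XS_1+S_2^*XS_2)$. If $Z$ is compact, then $\|\Psi_S^k(Z)\|\to0$. If $X-\Psi_S(X)\in\fS_\omega$, then $\Psi_S^k(X)$ converges in norm to a fixed point $\Psi_S^\infty(X)$ of $\Psi_S$. The difference $X-\Psi_S^\infty(X)$ is compact, and lies in $\cL$ if $X-\Psi_S(X)$ does.
\end{lem}
\begin{proof}
We have $\Psi_S^k(Z)=2^{-k}\sum_wS_w^*ZS_w$, where the $2^k$ words $S_w$ of length $k$ are isometries with orthogonal ranges. The sum $s_1(Y)+\dots+s_n(Y)$ is the supremum of $|\sum_{j\le n}\langle Y\xi_j,\eta_j\rangle|$ over pairs of orthonormal systems. Hence
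$$
\overline{s(\Psi_S^k(Z))}_n\le\overline{s(Z)}_{2^kn},
$$
which proves the first assertion. If $Z=X-\Psi_S(X)\in\fS_\omega$, then $\sum_k\overline{s(Z)}_{2^k}\le2\sum_js_j(Z)/j<\infty$. So $X-\Psi_S^\infty(X)=\sum_k\Psi_S^k(Z)$ converges in norm, and its singular values are dominated by $\tau(\overline{s(Z)})$. Remark \ref{largest} gives the last assertion.
\end{proof}

\section{Rigidity modulo an operator ideal}\label{rigidity}

The first theorem concerns $\cQ_\cJ$ itself. The second describes what remains after passing to the Calkin algebra.

\begin{teo}[Rigidity]\label{main}
For a proper operator ideal $\cJ$, consider the following conditions:
\begin{itemize}
\item[i)] $\cJ$ is Copson stable;
\item[ii)] there is a finite set of operators whose commutant modulo $\cJ$ is $\C I+\cJ$;
\item[iii)] every unital homomorphism $\cB(\cH)\to\cQ_\cJ$ is spatial;
\item[iv)] every automorphism of $\cQ_\cJ$ is inner.
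\end{itemize}
Then {\rm i)}$\Leftrightarrow${\rm ii)}$\Rightarrow${\rm iii)}$\Rightarrow${\rm iv)} in {\rm ZFC}. Under {\rm CH} the four conditions are equivalent, and $\cQ_\cJ$ has $2^{\aleph_1}$ automorphisms when they fail.
\end{teo}

\begin{teo}[The Macaev threshold]\label{macaev}
For a proper operator ideal $\cJ$, consider the following conditions:
\begin{itemize}
\item[i)] $\cJ\subseteq\fS_\omega$;
\item[ii)] there is a finite set of operators whose commutant modulo $\cJ$ is contained in $\C I+\cK$;
\item[iii)] every unital homomorphism $\cB(\cH)\to\cQ_\cJ$ is spatial modulo $\cK$;
\item[iv)] every automorphism of $\cQ_\cJ$ induces an inner automorphism of $\cQ_\cK$.
\end{itemize}
Then {\rm i)}$\Leftrightarrow${\rm ii)}$\Rightarrow${\rm iii)}$\Rightarrow${\rm iv)} in {\rm ZFC}. Under {\rm CH} the four conditions are equivalent, and $2^{\aleph_1}$ automorphisms of $\cQ_\cK$ are induced from $\cQ_\cJ$ when they fail.
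\end{teo}

We prove the two theorems together. The positive results are in Section \ref{positive} and the converses are in Section \ref{negative}.

\subsection{Proof of the rigidity statements}\label{positive}

Identify $\cH$ with $\cH_0\otimes\cH_0$, where $\cH_0$ is the full Fock space over $\C^2$. The creation operators $\ell_1,\ell_2$ form an irreducible row isometry on $\cH_0$, and $p=I-\ell_1\ell_1^*-\ell_2\ell_2^*$ has rank one. Put
$$
a_i=\ell_i\otimes I,\qquad b_i=I\otimes\ell_i .
$$
Fix an isometry $v\in\cB(\cH)$ with $vv^*=p\otimes I$. Then $vxv^*=p\otimes\tilde x$ for an isomorphism $x\mapsto\tilde x$ of $\cB(\cH)$ onto $\cB(\cH_0)$, and $x=v^*(I\otimes\tilde x)v$.

Let $\vp:\cB(\cH)\to\cQ_\cJ$ be a unital homomorphism. The projections $p\otimes I$ and $I\otimes p$ are equivalent to $I$, so their images have no compact lifts. By Lemma \ref{lifts} there are row isometries $A,B$ with $[A_i]=\vp(a_i)$ and $[B_i]=\vp(b_i)$.

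\begin{pro}\label{first}
If $\cJ\subseteq\fS_\omega$, then $\vp$ is spatial modulo $\cK$. If $\cJ\subseteq\cL$, then $\vp$ is spatial modulo $\cL$.
\end{pro}
\begin{proof}
Let $\cI$ be $\cK$ or $\cL$, respectively. Congruences in this proof are modulo $\cI$. A lift $X$ of $\vp(I\otimes\tilde x)$ satisfies $X-\Psi_A(X)\in\cJ$. By Lemma \ref{harmonic}, $\Psi_A^\infty(X)\equiv X$, and $\Psi_A^\infty(X)$ depends only on $x$. This dependence is linear. It is completely positive, because the image of a positive matrix $y^*y$ has a positive lift $Y^*Y$. Compressing by a lift of $\vp(v)$, we get a completely positive map $\theta$ on $\cB(\cH)$ such that $\theta(x)$ is congruent to the lifts of $\vp(x)$.

Split the Stinespring representation of $\theta$ into a multiple of the identity representation and a representation which annihilates $\cK$. This gives
$$
\theta(x)=W^*(x\otimes I_\cM)W+\theta'(x),
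$$
where $\theta'$ is completely positive and $\theta'(\cK)=0$. We may take $\cM$ separable, since $W$ has separable range. Let $\omega$ be a faithful state on $\cB(\cH)$. Take uncountably many diagonal projections of infinite rank whose pairwise products have finite rank. The values of $\omega\circ\theta'$ on them have finite sum, so $\theta'$ vanishes on one of them. Let $w$ be an isometry onto its range. Then $\theta'(wxw^*)=0$ for all $x$. Since $\vp(x)=\vp(w)^*\vp(wxw^*)\vp(w)$, there is $R:\cH\to\cH\otimes\cM$ such that the lifts of $\vp(x)$ are congruent to $R^*(x\otimes I)R$.

As $R^*R\equiv I$, we may assume that $R$ is a partial isometry. Put $P=RR^*$. The multiplicativity of $\vp$ gives $|(I-P)(x\otimes I)R|^2\in\cI$, so $(I-P)(x\otimes I)P\in\cI$ for all $x$. Thus $P$ commutes with $\cB(\cH)\otimes I$ modulo $\cI$. By the Johnson--Parrott theorem, $P=I\otimes Q+Z$ with $Z$ compact. If $\cI=\cL$, then $Z\in\cL$ by Lemma \ref{poincare}. The operator $Q$ is a projection, since $I\otimes(Q-Q^*Q)$ is compact. Hence $(I\otimes Q)R\equiv R$, and this operator is unitary modulo $\cI$ from $\cH$ to $\cH\otimes Q\cM$. The adjoint of its polar part is the required $V$.
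\end{proof}

It remains to descend from $\cL$ to $\cJ$. Linear averaging is not suitable here, because it may increase ranks and $\cJ$ need not be arithmetic mean closed. We use instead a matrix analogue of the conformal barycentre of Douady and Earle \cite{DE}. Related results for the rank alone are in \cite{KP,PR}; we need to control rank and norm at the same time. Let $G_N=U(N)\otimes I$ act on $\C^N\otimes\cH$.

\begin{lem}\label{barycentre}
There is an absolute constant $c\in\N$ such that the following hold for all $N,r\in\N$ and every compact operator $X$ on $\C^N\otimes\cH$.
\begin{itemize}
\item[i)] If $\varepsilon>0$ and $s_r(X-gXg^*)\le\varepsilon$ for all $g\in G_N$, then $s_{cr}(X-I_N\otimes Y)\le c\varepsilon$ for some $Y$ of finite rank.
\item[ii)] Let $\beta\in c_0^\downarrow$ be strictly positive, with $\tau(\beta)_1<\infty$. If $s_{rNn}(X-gXg^*)\le\beta_n$ for all $n$ and all $g\in G_N$, then there is a compact $Y$ such that $s_{8crNn}(X-I_N\otimes Y)\le3c\,\tau(\beta)_n$ for all $n$.
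\end{itemize}
\end{lem}
\begin{proof}
\noi i) Compress $X$ by $I_N\otimes P$, with $P$ a finite-rank projection so large that $X$ changes by at most $\varepsilon$. Then take real and imaginary parts and rescale. At the cost of absolute constants, we may thus assume that $\cH$ is finite-dimensional, $X=X^*$ and $\varepsilon=1/16$. Let $E$ denote the average over conjugation by $G_N$.

For $x=x^*$ and $y>0$ in $I_N\otimes\cB(\cH)$, put
$$
D=X-x+i(I+y),\qquad F(x,y)=2\log|\det D|-\log\det y .
$$
We can write $D=(I+y)^{1/2}(k+iI)(I+y)^{1/2}$ with $k=k^*$. Therefore
$$
F=\log\det\big((I+y)^2y^{-1}\big)+\log\det(I+k^2)
$$
has compact sublevel sets, and $(I+y)^{1/2}D^{-1}(I+y)^{1/2}$ is a contraction. Fix a minimum point of $F$. The differential
$$
dF=2\operatorname{Re}\operatorname{Tr}\big(D^{-1}(-dx+i\,dy)\big)-\operatorname{Tr}(y^{-1}dy)
$$
vanishes there, which means that $E(D^{-1})=(2iy)^{-1}$. So the contraction $Z=iy^{1/2}D^{-1}y^{1/2}$ satisfies $E(Z)=I/2$.

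By the resolvent identity,
$$
Z-gZg^*=iy^{1/2}D^{-1}\,(gXg^*-X)\,gD^{-1}y^{1/2}g^* .
$$
Hence $s_r(Z-gZg^*)\le1/16$, while $\|Z-gZg^*\|\le2$. For $n=32r$, the sum of the first $n$ singular values of $Z-gZg^*$ is at most $2r+n/16=n/8$. Averaging over $g$ gives $s_n(Z-I/2)\le1/8$. Choose $Z'$ with $\operatorname{rank}(Z-Z')<n$ and $\|Z'-I/2\|\le1/8$. Then $\|Z'^{-1}-2I\|\le2/3$, and so $s_n(Z^{-1}-2I)\le2/3$. On the other hand,
$$
Z^{-1}-2I=(y^{-1}-I)-i\,y^{-1/2}(X-x)y^{-1/2}.
$$
The real part gives $s_{2n}(y)\le3$, and the imaginary part gives $s_{2n}(y^{-1/2}(X-x)y^{-1/2})\le2/3$. It follows that $s_{6n}(X-x)\le2$.

\medskip
\noi ii) For $j\ge0$, item i) provides $Y_j$ with $s_{crN2^j}(X-I_N\otimes Y_j)\le c\beta_{2^j}$. Then $Y_{j+1}-Y_j=F_j+Z_j$, where $\operatorname{rank}F_j<3cr2^j$ and $\|Z_j\|\le2c\beta_{2^j}$. The operator $Y=Y_0+\sum_jZ_j$ is compact, and $Y-Y_j=\sum_{i\ge j}Z_i-\sum_{i<j}F_i$. Hence
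$$
s_{4crN2^j}(X-I_N\otimes Y)\le3c\,\tau(\beta)_{2^j}.
$$
Given $n$, apply this with $n\le2^j<2n$.
\end{proof}

\begin{pro}\label{second}
If $\cJ$ is Copson stable, then $\vp$ is spatial.
\end{pro}
\begin{proof}
By Remark \ref{largest} and Proposition \ref{first}, after a conjugation we may assume that $\vp$ takes values in the operators on $\cH'=\cH\otimes\cM$ modulo $\cJ$, and that the lifts of $\vp(x)$ belong to $x\otimes I+\cL$. We abbreviate $x\otimes I$ to $x$, and take the row isometries $A,B$ on $\cH'$. Put
$$
\partial X=(Xa_1-A_1X,\ Xa_2-A_2X),
$$
and use the same notation on $\C^N\otimes\cH'$, with $a_i$ and $A_i$ amplified. The main step is to find $T\in I+\cK$ with $\partial T\in\cJ$.

The operators $C_i=B^*A_i-(I_2\otimes A_i)B^*$ belong to $\cJ$. Choose $\al\in\Sigma(\cJ)$ and a strictly positive $\gamma\in\Sigma(\cL)$ with $s(C_i)\le\al$ and $s(a_i-A_i)\le\gamma$ for $i=1,2$. Let $k\ge1$ and $N=2^k$. We write $X=O_N(\beta)$ if $s_{CNn}(X)\le C\beta_n$ for all $n$, where $C\in\N$ is an absolute constant, and define $O_1(\beta)$ in the same way. Consider the isometry
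$$
B_{(k)}=B(I_2\otimes B)\cdots(I_{2^{k-1}}\otimes B):\ \C^N\otimes\cH'\to\cH' ,
$$
define $b_{(k)}$ likewise, and set $U_k=B_{(k)}^*b_{(k)}$. Then $U_k-I$ is compact. Since $a_i$ commutes with $b_j$, the $i$-th component of $\partial U_k$ is
$$
B_{(k)}^*(a_i-A_i)b_{(k)}+\big(B_{(k)}^*A_i-(I_N\otimes A_i)B_{(k)}^*\big)b_{(k)} .
$$
The second term telescopes into a sum, over $1\le m\le k$, of the operators $I_{2^{k-m}}\otimes C_i$ multiplied on both sides by contractions. The $m$-th summand lies within $\al_{2^{\lfloor m/2\rfloor}n}$ of an operator of rank less than $2^{-\lceil m/2\rceil}Nn$. So the second term has $2Nn$-th singular value at most $2\tau(\al)_n$. Therefore
$$
\partial U_k=O_N(\beta^k),\qquad\text{where }\ \beta^k_n=\tau(\al)_n+\gamma_{2^kn}.
$$

For $g\in G_N$, the operator $U_k-gU_kg^*$ is compact and its image under $\partial$ is $O_N(\beta^k)$. By Lemma \ref{poincare}, $U_k-gU_kg^*=O_N(\tau(\beta^k))$. Lemma \ref{barycentre} ii) gives a compact $Y_k$ with $U_k-I_N\otimes(I+Y_k)=O_N(\tau^2(\beta^k))$. Applying $\partial$ and cancelling the multiplicity $N$, we get
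\begin{equation}\label{approx}
\partial(I+Y_k)=O_1(\tau^2(\beta^k)),\qquad \tau^2(\beta^k)_n=\tau^3(\al)_n+\tau^2(\gamma)_{2^kn}.
\end{equation}
Since $\partial I=O_1(\gamma)$, Lemma \ref{poincare} also gives
\begin{equation}\label{tight}
Y_k=O_1(\tau^4(\al)+\tau^3(\gamma)).
\end{equation}
Delete a fixed number of initial terms from the Schmidt expansion of each $Y_k$. This makes $(Y_k)$ bounded in norm, and \eqref{approx} and \eqref{tight} persist with other constants. Let $Y$ be a WOT limit of a subsequence. By lower semicontinuity of the singular values, $Y$ is compact and $T=I+Y$ satisfies $\partial T=O_1(\tau^3(\al))$. Hence $\partial T\in\cJ$. After a finite-rank perturbation, $T$ is invertible.

The map $\vp'=[T]^{-1}\vp(\cdot)[T]$ is multiplicative, though perhaps not $*$-preserving, and $\vp'(a_i)=[a_i]$. Let $x\in I\otimes\cB(\cH_0)$. A lift of $\vp'(x)$ has the form $x+Z$, where $Z$ is compact and commutes with $a_1,a_2$ modulo $\cJ$. By Lemma \ref{poincare}, $\vp'(x)=[x]$. In particular $\vp'(b_i)=[b_i]$, so the same argument applies to $\cB(\cH_0)\otimes I$. Consequently $\vp'(vxv^*)=[vxv^*]$ for all $x\in\cB(\cH)$.

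Let $W\in I+\cK$ be a lift of $\vp(v)^*[Tv]$. Then
$$
\vp(x)[W]=\vp(v)^*\vp(vxv^*)[Tv]=[Wx],\qquad x\in\cB(\cH).
$$
So the compact operator $W^*W-I$ commutes with every $x$ modulo $\cJ$, and belongs to $\cJ$ by Lemma \ref{poincare}. The polar part $V$ of $W$ is Fredholm, $[V]=[W]$, and $\vp(x)=[VxV^*]$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{macaev}, first part]
Propositions \ref{first} and \ref{second} give i)$\Rightarrow$iii) in both theorems.

For iii)$\Rightarrow$iv), apply iii) to the composition of an automorphism with the quotient map. Surjectivity shows that every operator on $\cH\otimes\cM$ is a compact perturbation of some $x\otimes I$. Then $I\otimes(yy'-y'y)$ is compact, hence zero, for all $y,y'\in\cB(\cM)$. Thus $\dim\cM=1$, and $V$ defines the required unitary.

For i)$\Rightarrow$ii), let $\cJ\subseteq\fS_\omega$ and let $X$ commute modulo $\cJ$ with the eight operators $a_i,a_i^*,b_i,b_i^*$. Put $X_0=\Psi_a^\infty(X)\in X+\cK$. The commutators of $X_0$ with $b_i$ and $b_i^*$ are compact and fixed by $\Psi_a$, so they vanish by Lemma \ref{harmonic}. Then $X_0$ is fixed by $\Psi_b$, and in the same way it commutes with $a_i$ and $a_i^*$. By irreducibility, $X_0$ is a scalar. If $\cJ$ is Copson stable, Lemma \ref{poincare} gives $X-X_0\in\cJ$.
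\end{proof}

\subsection{Proof of the converse statements}\label{negative}

Assume now that $\cJ$ is not Copson stable. Put $\cI=\cJ$ if $\cJ\subseteq\fS_\omega$, and $\cI=\cK$ otherwise. We begin by choosing a sequence $\al\in\Sigma(\cJ)$.

If $\cJ\not\subseteq\fS_\omega$, choose it with $\tau(\al)_1=\infty$. If $\cJ\subseteq\fS_\omega$, consider
$$
\mu(\al)_n=\sup_{l\ge1}\,4^l\al_{2^{64^l}n}.
$$
We have $\mu^4(\al)_n\ge256^l\al_{2^{4\cdot64^l}n}$. Grouping the terms $4\cdot64^l\le k<4\cdot64^{l+1}$ in the definition of $\tau$ gives $\tau(\al)\le256(\al+\mu^4(\al))$. So $\Sigma(\cJ)$ is not invariant under $\mu$. Choose $\al\in\Sigma(\cJ)$ with $\mu(\al)\notin\Sigma(\cJ)$, normalized by $\tau(\al)_1\le1$.

In both cases, define
$$
\cN_m=\{X:\ s_n(X)\le2^{-m}\al_{2^mn}\text{ for all }n\},\qquad m\ge1 .
$$
These sets decrease with $m$ and are invariant under multiplication by contractions. They satisfy $\cN_{m+1}+\cN_{m+1}\subseteq\cN_m$. Moreover,
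\begin{equation}\label{sums}
X_m\in\cN_m\text{ for all }m\quad\Longrightarrow\quad\sum_mX_m\in\cJ .
\end{equation}
Indeed, $X_m$ lies within $2^{-m}\al_n$ of an operator of rank at most $\lceil2^{-m}n\rceil-1<2^{-m}n$, and so $s_n(\sum_mX_m)\le\al_n$.

\begin{lem}\label{ramps}
For each $l\ge1$, let $\cX_l$ be a set of at most $l$ self-adjoint contractions. There are $w_l\in\cU_\cJ(\cH)$ such that $[w_l,x]\in\cN_{2l}$ for $x\in\cX_l$, and such that $w_1w_2\cdots w_l$ converges strongly to a unitary $W\notin\C I+\cI$.
\end{lem}
\begin{proof}
Fix $l$, put $m=2l$, and let $E_0$ be a subspace of finite dimension $d\ge1$. As $l+1\le2^m$, there are subspaces $E_0\subset E_1\subset\cdots$ with $\dim E_k=2^{mk}d$ and $xE_k\subseteq E_{k+1}$ for $x\in\cX_l$. Let $z_k\in\T$ satisfy
$$
|z_k-z_{k+1}|\le\delta_k:=2^{-m-1}\al_{2^{m(k+2)}d}.
$$
Let $w_l$ equal $z_k$ on $E_k\ominus E_{k-1}$, where $E_{-1}=0$, and equal $I$ on $(\bigcup_kE_k)^\perp$. Each $x\in\cX_l$ is reduced by the last subspace and is block tridiagonal on its complement. Hence $\|[w_l,x]\|\le2\delta_0$, and $s_n([w_l,x])\le2\delta_k$ for $n>\dim E_k$. Taking the least $k\ge0$ with $n\le2^{m(k+1)}d$, we see that $[w_l,x]\in\cN_m$. It remains to choose $E_0$ and $(z_k)$.

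Suppose that $\cJ\not\subseteq\fS_\omega$. Then $\sum_k\delta_k=\infty$. So $z_k$ can start at $z_0=1$, visit $i$ and $-1$, return to $1$ and stay there. Then $w_l-I$ has finite rank. Let $E_0$ contain the ranges of $w_j-I$ for $j<l$. The ranges of the operators $w_l-I$ are then mutually orthogonal. So the product converges to a unitary $W$ which has both $i$ and $-1$ in its essential spectrum.

Suppose that $\cJ\subseteq\fS_\omega$. Take $d=1$, $L=4^m$ and $z_k=e^{it_k}$, where $t_k=\delta_k+\dots+\delta_{k+L-1}$. Then $w_l=e^{ih_l}$ with $h_l\ge0$ and $\|h_l\|\le2^{-m-1}$. Also $s_n(h_l)=t_k$ for the least $k$ with $n\le2^{mk}$. Since $L\delta_{k+L-1}\le t_k\le L\delta_k$ and $m(L+2)\le8^m$, we obtain
\begin{equation}\label{size}
\tfrac12\,4^l\al_{2^{64^l}n}\le s_n(h_l)\le L\al_n .
\end{equation}
Thus $w_l\in\cU_\cJ(\cH)$, and the product converges in norm to a unitary $W\in I+\cK$.

We show that the factors cannot cancel. Fix $l$. The operator $W$ is unitarily equivalent to $e^{ih_l}V$, where $V=(\prod_{j>l}w_j)(\prod_{j<l}w_j)$. The unitary $e^{-i\|h_j\|/2}w_j$ moves each unit vector by spherical distance at most $\|h_j\|/2$. By the triangle inequality, $V=e^{ih}$ for a compact $h$ with $0\le h\le\sum_j\|h_j\|\le1/2$. Put $x=\tan(h_l/2)$ and $y=\tan(h/2)$. These are positive contractions, and
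$$
(I-ix)(e^{ih_l}-e^{-ih})(I+iy)=2i(x+y).
$$
Hence $s_n(W-I)=s_n(e^{ih_l}-e^{-ih})\ge s_n(x+y)\ge s_n(h_l)/2$. By \eqref{size}, $s(W-I)\ge\mu(\al)/4$. So $W-I\in\cK\setminus\cJ$, and $W\notin\C I+\cJ$.
\end{proof}

A \textit{string} is a sequence $\bu=(u_l)_{l\ge1}$ in $\cU_\cJ(\cH)$ whose partial products $U_l=u_1\cdots u_l$ converge strongly to a unitary $U(\bu)$; we set $U_0=I$. A \textit{test} is a sequence $(x_l)$ of self-adjoint contractions. For a set $\cC$ of tests, write $\bu'\sim_\cC\bu$ if, for every $(x_l)\in\cC$ and every $j\in\N$,
$$
u_l'^*x_lu_l'-u_l^*x_lu_l\in\cN_{l+j}\qquad\text{for all large }l .
$$
This is an equivalence relation. A self-adjoint contraction $x$ and a string $\bu$ determine the test $x^\bu=(U_{l-1}^*xU_{l-1})_l$.

\begin{lem}\label{strings}
Strings have the following properties.
\begin{itemize}
\item[i)] If $\bu'\sim_\cC\bu$ and $x^\bu\in\cC$, then $U(\bu')^*xU(\bu')-U(\bu)^*xU(\bu)\in\cJ$.
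\item[ii)] Given $\bu$ and a countable $\cC$, there is $\bu'\sim_\cC\bu$ with $U(\bu')U(\bu)^*\notin\C I+\cI$.
\item[iii)] Let $\cC_1\subseteq\cC_2\subseteq\cdots$ be countable, and suppose that $\bu^n\sim_{\cC_m}\bu^m$ whenever $m\le n$. Then there is a string $\bu$ with $\bu\sim_{\cC_m}\bu^m$ for all $m$.
\end{itemize}
\end{lem}
\begin{proof}
For a fixed string $\bu$, the formula $w_l=U_{l-1}u_l'u_l^*U_{l-1}^*$ defines a bijection between sequences $(u_l')$ and $(w_l)$ in $\cU_\cJ(\cH)$. With $W_l=w_1\cdots w_l$ we have $u_1'\cdots u_l'=W_lU_l$. Moreover, $u_l'^*x_lu_l'-u_l^*x_lu_l$ has the same singular values as $[w_l,U_{l-1}x_lU_{l-1}^*]$.

\medskip
\noi i) The commutator $[w_l,x]$ lies in $\cJ$ for all $l$, and in $\cN_l$ for large $l$. For $W=\lim_lW_l=U(\bu')U(\bu)^*$, \eqref{sums} gives
$$
WxW^*-x=\sum_lW_{l-1}[w_l,x]W_l^*\in\cJ .
$$

\noi ii) Apply Lemma \ref{ramps}, with $\cX_l$ consisting of the operators $U_{l-1}x_lU_{l-1}^*$ for the first $l$ tests in $\cC$.

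\medskip
\noi iii) We choose $0=l_1<l_2<\cdots$ and put $u_l=u_l^n$ for $l_n<l\le l_{n+1}$. Enumerate $\bigcup_m\cC_m$. For $n\ge2$, take $l_n$ so large that
$$
(u_l^n)^*x_lu_l^n-(u_l^m)^*x_lu_l^m\in\cN_{l+n}
$$
whenever $l>l_n$, $m\le n$, and $(x_l)\in\cC_m$ is among the first $n$ tests. This gives the required relations, provided that $\bu$ is a string.

Let $\rho$ be a complete metric for the Polish group $\cU(\cH)$ with the strong topology. Let $G_n=U_{l_n}\prod_{l>l_n}u_l^n$. With $l_1,\dots,l_{n-1}$ fixed and $l_n\to\infty$, we have $U_{l_n}\to G_{n-1}$, and $u^n_{l_n+1}\cdots u^n_l\to I$ uniformly in $l>l_n$. So we can also require that
$$
\rho(U_{l_n}u^n_{l_n+1}\cdots u_l^n,\,G_{n-1})\le2^{-n}\qquad\text{for all }l>l_n .
$$
Then $\rho(G_n,G_{n-1})\le2^{-n}$, and $(U_l)$ is a Cauchy sequence.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{macaev}, second part]
Apply items ii) and i) of Lemma \ref{strings} to the constant string $u_l=I$. Any countably many operators then commute modulo $\cJ$ with a unitary outside $\C I+\cI$. This proves ii)$\Rightarrow$i) in both theorems.

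Assume CH, and list the self-adjoint contractions as $(x_\xi)_{\xi<\omega_1}$. To each $0$--$1$ sequence $\sigma$ of countable ordinal length we assign a string $\bu_\sigma$ and a countable set of tests $\cC_\sigma$, so that
$$
\cC_\sigma\subseteq\cC_{\sigma'}\quad\text{and}\quad\bu_{\sigma'}\sim_{\cC_\sigma}\bu_\sigma\qquad\text{whenever }\sigma'\text{ extends }\sigma .
$$
Write $U_\sigma=U(\bu_\sigma)$. We start with the constant string and no tests. At a limit length, take the union of the earlier sets of tests, and apply Lemma \ref{strings} iii) along a cofinal sequence.

Suppose that $\sigma$ has length $\xi$. Put $\bu_{\sigma0}=\bu_\sigma$, and obtain $\bu_{\sigma1}$ from Lemma \ref{strings} ii). By Lemma \ref{lifts} iii), there is a self-adjoint contraction $y$ with
\begin{equation}\label{split}
U_{\sigma0}^*yU_{\sigma0}-U_{\sigma1}^*yU_{\sigma1}\notin\cI .
\end{equation}
For $i=0,1$, form $\cC_{\sigma i}$ by adding to $\cC_\sigma$ the three tests $x^{\bu_{\sigma i}}$ with $x=y$, $x=x_\xi$ and $x=U_{\sigma i}x_\xi U_{\sigma i}^*$.

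Let $f\in\{0,1\}^{\omega_1}$. By Lemma \ref{strings} i), for every $x$ the class $[U_{f|\xi}^*xU_{f|\xi}]$ is eventually constant in $\xi$. Its eventual value $\vp_f([x])$ defines an injective unital endomorphism of $\cQ_\cJ$. The third test puts $[x_\xi]$ in its range, so $\vp_f$ is an automorphism. By \eqref{split} and the first test, distinct $f$ give automorphisms which differ modulo $\cI$. There are $2^{\aleph_1}$ of them, whereas $\cQ_\cJ$ and $\cQ_\cK$ have only $\aleph_1$ inner automorphisms. Hence iv) fails whenever i) does, in both theorems.
\end{proof}

\subsection{Remarks and consequences}

\begin{exas}
i) The finite-rank operators are Copson stable. So are the Schatten ideals $\fS_p$, $0<p<\infty$, because $\sum_n\al_{2^kn}^p\le2^{-k}\sum_n\al_n^p$.

\medskip
\noi ii) The Macaev ideal is not contained in $\cL$, so it is not Copson stable. By Theorem \ref{macaev}, an automorphism of the Calkin algebra is inner if and only if it is induced by an automorphism of $\cB(\cH)/\fS_\omega$. Under CH, $\fS_\omega$ is the largest ideal with this property.

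\medskip
\noi iii) Smallness of the ideal does not give rigidity. Below any strictly positive element of $c_0^\downarrow$ there is a strictly positive $\al\in c_0^\downarrow$ which is constant on intervals $(n_{m-1},n_m]$ with $n_m/n_{m-1}\to\infty$. For each fixed $k$, the ratio $\tau(\al)_n/\al_{\lceil n/k\rceil}$ tends to infinity along $n=\lceil\sqrt{n_{m-1}n_m}\,\rceil$. So every proper ideal other than the finite-rank operators contains a principal ideal which is not Copson stable.
\end{exas}

Following \cite{BPW}, two orthonormal bases are called \textit{$\cJ$-equivalent} when an element of $\cU_\cJ(\cH)$ maps one onto the other, term by term; see \cite{CM} for a criterion. The next result identifies the classes of bases, up to a common phase, with the automorphisms of index zero.

\begin{cor}
Let $\cJ$ be Copson stable. There is an exact sequence
$$
1\longrightarrow\T\cdot\cU_\cJ(\cH)\longrightarrow\cU(\cH)\longrightarrow\operatorname{Aut}(\cQ_\cJ)\longrightarrow\Z\longrightarrow0 .
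$$
The automorphisms of $\cQ_\cJ$ permute the images of the diagonal algebras of orthonormal bases. If $\cI$ is a proper ideal and $\cQ_\cI$ embeds unitally in $\cQ_\cJ$, then $\cI=\cJ$.
\end{cor}
\begin{proof}
By Theorem \ref{main} and Lemma \ref{lifts}, each automorphism is implemented by a Fredholm partial isometry, which is unique modulo $\cJ$ up to a phase. Its index defines the map to $\Z$. Modulo finite rank, such a partial isometry is a unitary times a power of the shift of a given basis, or of its adjoint. The shift normalizes the diagonal algebra modulo finite rank. This proves the first two assertions. For the last one, the kernel of a spatial homomorphism is $\cJ$ if $\dim\cM<\infty$, and is $\{0\}$ otherwise.
\end{proof}

\section{On the symmetrically normed ideals $\fS_\Phi$}\label{normed}

For a symmetric norming function $\Phi$, put $\|X\|_\Phi=\sup_k\Phi(s_1(X),\dots,s_k(X),0,\dots)$ and $\fS_\Phi=\{X\in\cK:\|X\|_\Phi<\infty\}$ (see \cite{GK}). We show that for these ideals the outer automorphisms of Theorem \ref{main} cannot be obtained in ZFC.

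\begin{teo}\label{oca}
Assume {\rm OCA}. For every symmetric norming function $\Phi$, all automorphisms of $\cB(\cH)/\fS_\Phi$ are inner.
\end{teo}

We use OCA through two published results. The first is Farah's theorem \cite{Fa}, which is the case $\fS_\Phi=\cK$. The second is the principle OCA$_\infty$, which Moore \cite[\S5]{Mo} derived from OCA. It concerns open graphs $\Gamma_0\supseteq\Gamma_1\supseteq\cdots$ on a separable metrizable space $\cX$, and states that one of the following holds:
\begin{enumerate}
\item $\cX=\bigcup_m\cX_m$, where $\cX_m$ contains no edge of $\Gamma_m$;
\item there is an injection $f$ of an uncountable subset of $\{0,1\}^\N$ into $\cX$ such that $\{f(s),f(t)\}\in\Gamma_{\Delta(s,t)}$ for $s\ne t$, where $\Delta(s,t)$ is the length of the common initial segment of $s$ and $t$.
\end{enumerate}
We also use standard facts on Baire category and Borel selection from \cite{Ke}.

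From now on $\cJ=\fS_\Phi\ne\cK$. Then the $\Phi$-norm of a projection of rank $k$ tends to infinity with $k$, and $\cJ$ is the set of all bounded operators of finite $\Phi$-norm. This norm is WOT lower semicontinuous, and $\fS_1\subseteq\cJ$. Let $\vp$ be an automorphism of $\cQ_\cJ$, and write $\vp(x)$ for $\vp([x])$. By Farah's theorem and Lemma \ref{lifts}, after composing with an inner automorphism we may assume that
\begin{equation}\label{idK}
\text{the lifts of }\vp(x)\text{ belong to }x+\cK\text{ for every }x .
\end{equation}
In particular, the image of a contraction has a lift in the closed ball $\mathbb B$ of radius $2$.

Write $\cH=\bigoplus_t\C^{|t|}$, where $t$ runs over the nonempty finite $0$--$1$ words. Each $\eta\in\{0,1\}^\N$ defines an embedding $\iota_\eta:\prod_nM_n(\C)\to\cB(\cH)$, which places the $n$-th coordinate on the block $\eta|n$. Choose finite sets $F_n\subset U(n)$ which are $2^{-n}$-dense in the trace norm. For $\Lambda\subseteq\N$, regard the compact space $\sF_\Lambda=\prod_{n\in\Lambda}F_n$ as a subset of $\prod_nM_n(\C)$, with zero coordinates outside $\Lambda$. Put $\sF=\sF_\N$.

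\begin{lem}\label{sigma}
There are $\eta\in\{0,1\}^\N$, a comeagre set $\Omega\subseteq\sF$ and Borel maps $\Theta_m:\sF\to\mathbb B$, $m\geq0$, such that every $x\in\Omega$ satisfies $[\Theta_m(x)]=\vp(\iota_\eta(x))$ for some $m$.
\end{lem}
\begin{proof}
Choose lifts $L(\eta,x)\in\mathbb B$ of $\vp(\iota_\eta(x))$, and projections $P(\eta)$ lifting $\vp(\iota_\eta(1))$. Give $\cX=\{0,1\}^\N\times\sF$ the separable metrizable topology induced by $(\eta,x)\mapsto(\eta,x,L(\eta,x),P(\eta))$, with the strong topology on the operators. Call $(\eta,x)$ and $(\eta',x')$ \textit{compatible} if $\eta\ne\eta'$, and $x_n=x_n'$ whenever $\eta|n=\eta'|n$. Let $\Gamma_m$ consist of the compatible pairs for which, in the obvious notation,
$$
\max\{\|LP'-PL'\|_\Phi,\ \|L'P-P'L\|_\Phi\}>m .
$$
These graphs are open.

Suppose that the second alternative of OCA$_\infty$ holds. The points in the range of $f$ are pairwise compatible. So there is a block diagonal contraction $z$ with $z\iota_\eta(1)=\iota_\eta(x)$ for all of them. Let $Z$ lift $\vp(z)$. For some $C$, uncountably many of these points satisfy $\|L-PZ\|_\Phi\le C$ and $\|L-ZP\|_\Phi\le C$. For any two of them,
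$$
\|LP'-PL'\|_\Phi=\|(L-PZ)P'-P(L'-ZP')\|_\Phi\le2C .
$$
This is impossible, because $\Delta$ is unbounded on every infinite set. Hence the first alternative holds.

For $O$ in a countable base of $\cX$, let $\cY_{m,O}$ be the set of points of $\cX_m\cap O$ which are compatible with no point of $\cX_m\cap O$. If $(\eta,x),(\eta',x')\in\cY_{m,O}$ and $\eta\ne\eta'$, then $x$ and $x'$ differ at a coordinate $n\le\Delta(\eta,\eta')$. So the sections of $\cY_{m,O}$ over distinct $\eta$ have disjoint closures in $\sF$, and all but countably many are nowhere dense. Fix $\eta$ for which the sections are nowhere dense for all $m$ and $O$. Let $\Omega$ be the complement of their union.

Let $R_m$ be the closure of $\{(x,L(\eta,x)):(\eta,x)\in\cX_m\}$ in the compact space $\sF\times(\mathbb B,\mathrm{WOT})$. Suppose that $x\in\Omega$, $(\eta,x)\in\cX_m$ and $(x,Y)\in R_m$. There are points $(\eta^j,x^j)\in\cX_m$ which are compatible with $(\eta,x)$ and converge to it. Fix $j$. If $(\eta,y)\in\cX_m$ and $y$ is close enough to $x$ in $\sF$, then $(\eta,y)$ is also compatible with $(\eta^j,x^j)$. Therefore
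$$
\|(L(\eta,y)-L(\eta,x))P(\eta^j)\|_\Phi\le2m .
$$
Let $(y,L(\eta,y))\to(x,Y)$ and then $j\to\infty$. We get $\|(Y-L(\eta,x))P(\eta)\|_\Phi\le2m$, so $[YP(\eta)]=\vp(\iota_\eta(x))$. It suffices to put $\Theta_m(x)=Y_m(x)P(\eta)$, where $Y_m$ is a Borel selector for the compact set $R_m$, extended by zero.
\end{proof}

Fix this $\eta$, and write $\iota=\iota_\eta$ and $\psi=\vp\circ\iota$. We say that a map $\Theta$ is \textit{correct at $x$} if $[\Theta(x)]=\psi(x)$.

\begin{lem}\label{continuous}
There are an infinite set $\Lambda\subseteq\N$ and a strongly continuous map $\Theta:\sF_\Lambda\to\mathbb B$ which is correct at every point.
\end{lem}
\begin{proof}
For infinite $\Lambda$, a \textit{box} in $\sF_\Lambda$ is a set $z+\sF_{\Lambda'}$, with $\Lambda'\subseteq\Lambda$ infinite and $z\in\sF_{\Lambda\setminus\Lambda'}$. It is well known that a nonmeagre set with the Baire property contains a box. Indeed, it contains the intersection of a sequence of dense open subsets of some cylinder. At the $k$-th step we leave one new coordinate free. We then fix finitely many further coordinates, so that every choice of the free ones leads into the $k$-th open set.

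Let $Q_\Lambda$ be a projection lifting $\psi(1_\Lambda)$. It is enough to find, for some infinite $\Lambda$, a Borel map $\Theta$ on $\sF_\Lambda$ which is correct on a comeagre set. Such a map is continuous and correct on some box $z+\sF_{\Lambda'}$, and then $x\mapsto\Theta(z+x)Q_{\Lambda'}$ is as required.

Suppose that there is no such map. We claim that every box $z+\sF_\Lambda$ in $\sF$ contains a box at no point of which a given $\Theta_m$ is correct. Split $\Lambda$ into infinite sets $\Lambda'$ and $\Lambda''$. On $\sF_{\Lambda'}\times\sF_{\Lambda''}$ put
$$
\Xi(x,y)=\Theta_m(z+x+y)Q_{\Lambda'},\qquad G=\{(x,y):[\Xi(x,y)]=\psi(x)\}.
$$
Each section $G_x$ is Borel. If all of them were comeagre, we would have
$$
G=\{(x,y):\ \Xi(x,y)-\Xi(x,y')\in\cJ\text{ for comeagre many }y'\},
$$
which is a Borel set by \cite[Thm. 16.1]{Ke}. By the Kuratowski--Ulam theorem, some $\Xi(\cdot,y)$ would then be correct on a comeagre set, contrary to our assumption. Hence, for some $x$, the complement of $G_x$ contains a box. Its translate by $z+x$ proves the claim.

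Starting from a box inside $\Omega$, apply the claim for $m=0,1,\dots$ in turn. The resulting compact sets decrease, and a point in their intersection contradicts Lemma \ref{sigma}.
\end{proof}

Consider now any decomposition $\cH=\bigoplus_{n\ge1}E_n$ into nonzero finite-dimensional subspaces, and let $\cA=\prod_n\cB(E_n)$. Suppose that $X$ commutes with $\cA$ modulo $\cJ$. By the closed graph theorem, $\|gXg^*-X\|_\Phi$ is bounded on the compact group $\prod_n\cU(E_n)$. Averaging over this group, we obtain
\begin{equation}\label{average}
X-z\in\cJ,\qquad\text{where }\ z=\int gXg^*\,dg=\bigoplus_nz_nI_{E_n},\quad z_n\in\C .
\end{equation}

\begin{lem}\label{blocks}
For every such algebra $\cA$ there is a unitary $u\in\cQ_\cJ$ with $\vp(x)=u[x]u^*$ for all $x\in\cA$.
\end{lem}
\begin{proof}
Take $\Lambda$ and $\Theta$ from Lemma \ref{continuous}. Since $\fS_1\subseteq\cJ$, the lower semicontinuous function $\|\Theta(x)\Theta(x')-\Theta(x'')\|_\Phi$ is finite on the compact space
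$$
\prod_{n\in\Lambda}\{(x_n,x_n',x_n'')\in F_n^3:\ \|x_nx_n'-x_n''\|_1\le3\cdot2^{-n}\}.
$$
By Baire's theorem it is bounded by some $C$ on a cylinder. Let $(c,c',c'')$ be the finitely many fixed coordinates of this cylinder, and $\Lambda'$ the set of free ones. Let $G=\prod_{n\in\Lambda'}U(n)$, and let $r:G\to\sF_{\Lambda'}$ be a Borel map which picks nearest points coordinatewise. Then
$$
\|\Theta(c+r(g))\,\Theta(c'+r(h))-\Theta(c''+r(gh))\|_\Phi\le C,\qquad g,h\in G .
$$
Multiply on the right by $\iota(h)^*$ and integrate with respect to Haar measure. We get $\psi(g)[T']=[T''\iota(g)]$, where
$$
T'=\int_G\Theta(c'+r(h))\iota(h)^*dh,\qquad T''=\int_G\Theta(c''+r(h))\iota(h)^*dh .
$$
The case $g=1_{\Lambda'}$ allows us to replace $T'$ by $T''$. By linearity, $\psi(x)[T'']=[T''\iota(x)]$ for all $x\in\prod_{n\in\Lambda'}M_n(\C)$. By \eqref{idK}, the integrand of $T''$ differs from $\iota(1_{\Lambda'})$ by a bounded Borel function with values in the separable Banach space $\cK$. That function is Bochner integrable, so $T''-\iota(1_{\Lambda'})$ is compact.

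Choose an isometry $w$ which maps the subspaces $E_n$ into distinct blocks $\eta|k$, $k\in\Lambda'$. Let $T\in I+\cK$ be an invertible lift of $\vp(w)^*[T''w]$. For $x\in\cA$,
$$
\vp(x)[T]=\vp(w)^*\vp(wxw^*)[T''w]=[Tx].
$$
So $T^*T$ commutes with $\cA$ modulo $\cJ$. Its average $z$ in \eqref{average} is positive and invertible, and we can take $u=[Tz^{-1/2}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oca}]
Given a decomposition $(E_n)$ as above, consider, as in \cite{Fa}, the algebras
$$
\cA_0=\prod_n\cB(E_{2n-1}\oplus E_{2n}),\qquad\cA_1=\cB(E_1)\times\prod_n\cB(E_{2n}\oplus E_{2n+1}).
$$
Their sum $\cT$ is the space of block tridiagonal operators. By Lemma \ref{blocks}, a unitary $u_i$ implements $\vp$ on $\cA_i$. Then $u_1^*u_0$ commutes with the image of $\cA$. By \eqref{average} and polar decomposition, $u_1^*u_0=[z]$ with $z=\bigoplus_nz_nI_{E_n}$ and $|z_n|=1$. Solving recursively, write $z=z^{(1)}(z^{(0)})^*$ with $z^{(i)}$ a unitary in the centre of $\cA_i$. Then $u_0[z^{(0)}]=u_1[z^{(1)}]$ implements $\vp$ on $\cT$.

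Let $\nu_n$ be the $\Phi$-norm of the projection $P_n$ onto $E_n$. Call the decomposition \textit{sparse} if $\nu_{n+1}\ge2^n\nu_n$ for all $n$. In that case the commutant of $\cT$ modulo $\cJ$ is $\C I+\cJ$. To see this, by \eqref{average} it suffices to consider $z=\sum_nz_nP_n$ in this commutant. There is an isometry $S\in\cT$ which maps each $E_n$ into $E_{n+1}$, so
$$
S^*zS-z=\sum_n(z_{n+1}-z_n)P_n\in\cJ .
$$
Thus $|z_{n+1}-z_n|\le C/\nu_n$ for some $C$. The limit $z_\infty$ exists, and $\sum_n|z_\infty-z_{n+1}|\nu_n\le\sum_n2C\nu_n/\nu_{n+1}<\infty$. Therefore $z-z_\infty I\in\cJ$.

Fix a sparse decomposition, and let $u$ implement $\vp$ on its space $\cT$. Given $x\in\cB(\cH)$, group consecutive blocks into a sparse decomposition $(E_n')$, with projections $P_n'$, such that
$$
\Big\|P_n'x\sum_{k>n+1}P_k'\Big\|_1+\Big\|\sum_{k>n+1}P_k'xP_n'\Big\|_1\le2^{-n}.
$$
The corresponding space $\cT'$ contains $\cT$, and $x\in\cT'+\fS_1$. A unitary $u'$ which implements $\vp$ on $\cT'$ is a scalar multiple of $u$, by the previous paragraph. Hence $\vp(x)=u[x]u^*$.
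\end{proof}

\begin{cor}\label{indep}
Let $\Phi$ be a symmetric norming function. Suppose that there is a constant $C$ with
\begin{equation}\label{boyd}
\Phi(\tau(\al))\le C\,\Phi(\al)\qquad\text{for all finitely supported }\al\in c_0^\downarrow .
\end{equation}
Then, in {\rm ZFC}, all automorphisms of $\cB(\cH)/\fS_\Phi$ are inner. If there is no such constant, this assertion is false under {\rm CH} and true under {\rm OCA}, and so it is independent of {\rm ZFC}.
\end{cor}
\begin{proof}
Condition \eqref{boyd} implies that $\fS_\Phi$ is Copson stable, by monotone convergence. If it fails, choose $\al^k$ with $\Phi(\al^k)\le2^{-k}$ and $\Phi(\tau(\al^k))\ge k$. Then $\sum_k\al^k$ shows that $\fS_\Phi$ is not Copson stable. Now apply Theorems \ref{main} and \ref{oca}. Each of CH and OCA holds in a forcing extension of any given model of ZFC (see \cite{Fa}), and the truth of \eqref{boyd} is unchanged by forcing.
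\end{proof}

\begin{rem}
By Boyd's theorem \cite{Bo}, \eqref{boyd} says that the upper Boyd index of $\Phi$ is finite, in the normalization where $\ell^p$ has index $p$. The independent case includes the Macaev ideal. For ideals which are neither Copson stable nor of the form $\fS_\Phi$, Theorem \ref{main} gives outer automorphisms under CH, but we have not determined whether OCA excludes them.
\end{rem}

\end{document}
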